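\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\E}{\mathbf E}
\newcommand{\rk}{\operatorname{rk}_\pm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf 1}

\title{Optimal Sign-Rank Bounds for the\\ Intersection of Two Halfspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{sign-rank} of a $\pm1$ matrix is the smallest rank of a real matrix with the same signs. We prove that the class of intersections of two halfspaces on $\{0,1\}^n$ has sign-rank $2^{\Omega(n)}$. This is optimal up to the constant in the exponent. It improves the $2^{\Omega(\sqrt n)}$ bound of Bun and Juvekar (2026) and extends Sherstov's threshold degree bounds (2009) from polynomials to arbitrary feature maps. As a consequence, intersection can raise the unbounded-error communication complexity of a problem from $O(\log n)$ to $\Omega(n)$.

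We also prove that intersections of two halfspaces have unbounded sign-rank in a fixed dimension. Thus constant sign-rank is not closed under intersection, which answers a question of Hatami, Hatami, Pires, Tao, and Zhao (2022).

Neither proof uses Forster's method. We instead rescale the rows and columns of an assumed low-rank representation so as to control it near the common boundary of the two halfspaces, and show that it behaves there like a polynomial.
\end{abstract}

\tableofcontents

\section{Introduction}

A standard way to learn a class $\mathcal C$ of Boolean functions is to write each member as the sign of a linear combination of a few fixed real functions, called features. When the features are the monomials of low degree, the relevant measure is the \emph{threshold degree}, the least degree of a polynomial with the required signs. When the features are unrestricted, the least number of them is the \emph{sign-rank} of $\mathcal C$, also known as its dimension complexity. Formally, the sign-rank $\rk(A)$ of a $\pm1$ matrix $A$ is the least rank of a real matrix $K$ with $A_{xy}K_{xy}>0$ for all $x,y$, and $\rk(\mathcal C)$ is the sign-rank of $[f(x)]_{x,\,f\in\mathcal C}$. If every function in a class $\mathcal C$ on $\{0,1\}^n$ has threshold degree at most $D$, then
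\begin{equation}\label{eq:deg}
\rk(\mathcal C)\le\binom n0+\binom n1+\dots+\binom nD.
\end{equation}
Lower bounds on sign-rank are therefore stronger than lower bounds on threshold degree. They also govern communication. Paturi and Simon~\cite{PS} showed that the unbounded-error communication complexity of $A$ is $U(A)=\log_2\rk(A)\pm O(1)$.

A single halfspace has threshold degree at most $1$. The intersection of two has been studied since Minsky and Papert~\cite{MP} proved that its threshold degree is unbounded. O'Donnell and Servedio~\cite{OS} obtained a bound of $\Omega(\log n/\log\log n)$. Sherstov~\cite{She1} raised it to $\Omega(\sqrt n)$, then to the optimal $\Omega(n)$~\cite{She2}, and later made the optimal construction explicit~\cite{She3}.

Progress on sign-rank has been slower. Bun, Mande, and Thaler~\cite{BMT} proved a bound of $n^{\Omega(\log n)}$. Recently, Bun and Juvekar~\cite{BJ} proved a bound of $2^{\Omega(d)}$ for points with $d$ coordinates of $O(d)$ bits each, which gives $2^{\Omega(\sqrt n)}$ on $\{0,1\}^n$. Meanwhile, Alman, Patel, and Servedio~\cite{APS} showed how to learn the intersection of two halfspaces in time $2^{\tilde O(\sqrt n)}$. These results left open the possibility that $\sqrt n$ is the right exponent for sign-rank. We show that the right exponent is $n$. We state our results in Sections~\ref{sec:r1} and~\ref{sec:r2} and outline the proofs in Section~\ref{sec:tech}.

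\subsection{Results for the hypercube}\label{sec:r1}

Our main result is the following.

\begin{theorem}[Intersection of two halfspaces]\label{thm:cube}
Let $\mathcal C_n$ be the class of intersections of two halfspaces on $\{0,1\}^n$. Then
\[ \rk(\mathcal C_n)=2^{\Omega(n)}. \]
\end{theorem}

\noindent
Every class on $\{0,1\}^n$ has sign-rank at most $2^n$, so only the constant in the exponent can be improved. By~\eqref{eq:deg}, the theorem implies that some intersection of two halfspaces has threshold degree $\Omega(n)$, as in~\cite{She1,She2}. It also shows that no exact reduction to learning one halfspace over a fixed feature map can use dimension comparable to the running time of~\cite{APS}.

For a sign matrix $A$, let $A\wedge A$ be the matrix with entry $A_{xy}\wedge A_{x'y'}$ in row $(x,x')$ and column $(y,y')$.

\begin{theorem}[Unbounded-error communication]\label{thm:upp}
For every large $n$, there is a $2^n\times2^n$ sign matrix $A$ with $\rk(A)\le n$ and $\rk(A\wedge A)=2^{\Omega(n)}$. In particular,
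\[ U(A)=O(\log n),\qquad U(A\wedge A)=\Theta(n). \]
\end{theorem}

\noindent
The previous separations were $O(\log n)$ versus $\Omega(\log^2n)$~\cite{BMT} and $O(\log n)$ versus $\Omega(\sqrt n)$~\cite{BJ}. A linear bound was anticipated in~\cite{BMT} and is the first open question of~\cite{BJ}. Unlike the matrices in those papers, ours is not explicit: its columns are randomly chosen halfspaces.

\subsection{Results for fixed dimension}\label{sec:r2}

Hatami et al.~\cite{HHPTZ} asked whether $\rk(A\wedge A)$ is bounded by any function of $\rk(A)$. The second open question of~\cite{BJ} asks this for the matrices
\[ \HS_{N,d}=\bigl[\sgn(\langle x,y\rangle-\tfrac12)\bigr]_{x,y\in\{-N,\dots,N\}^d}, \]
with $d$ fixed and $N\to\infty$. These have sign-rank at most $d+1$. We answer both questions in the negative.

\begin{theorem}[Fixed dimension]\label{thm:fixed}
For every fixed $d\ge14$,
\[ \Omega\bigl((\log N)^{1/3}\bigr)\le\rk(\HS_{N,d}\wedge\HS_{N,d})\le(\log N)^{O(1)}. \]
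\end{theorem}

\noindent
This gives an explicit problem on $n$-bit inputs with $U(A)=O(1)$ and $U(A\wedge A)=\Theta(\log n)$. The upper bound is the construction of Beigel, Reingold, and Spielman~\cite{BRS}. The lower bound is new, and it is known that VC dimension, monochromatic rectangles, and Forster's method give only constant bounds here~\cite{HHPTZ}. We do not claim that $14$ or $1/3$ is best possible. Nor do we know whether $U(A)=O(1)$ is compatible with $U(A\wedge A)=\omega(\log n)$.

\subsection{Our techniques}\label{sec:tech}

Let $K$ be a low-rank matrix whose rows are points, whose columns are pairs of halfspaces, and whose signs give the intersection. The \emph{level} of an entry is the pair $(s,t)$ of values that the two affine forms take at the point. As in symmetrization~\cite{MP} and its spherical version in~\cite{BJ}, we wish to replace $K$ by a function $\phi(s,t)$ of the level alone and show that $\phi$ is nearly a polynomial.

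The difficulty is that the entries of $K$ may have wildly different magnitudes. Earlier work~\cite{RS,BMT,BJ} normalizes $K$ by Forster's theorem~\cite{For}. That theorem makes many entries large under a product distribution, but it allows the rare entries at small levels to be negligible. We normalize the rare entries directly.

\medskip\noindent\emph{The hypercube.}
We scale the rows and columns by minimizing a convex functional of the kind that is dual to optimal transport with capacity constraints~\cite{KM}. After scaling, very few of the relevant entries are large, yet the moderately large entries support a fractional matching. We cover each level by random rectangles that sample well from both rows and columns, much as random subspaces sample the sphere~\cite{KR}. If moderately large entries were rare, such a rectangle would contain a big diagonally dominant submatrix, which is impossible at low rank. The average $\phi$ is therefore not negligible. A pattern matrix~\cite{She4} then shows that $\phi$ has small high-order differences at every scale, \emph{relative to its permitted size at that scale}. Section~\ref{sec:corner} rules out such a function, using geometrically spaced nodes as in~\cite{New,She1}.

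\medskip\noindent\emph{Fixed dimension.}
Here we prove a Ramsey-type statement. We group the rows and columns into types by a covering argument, as in regularity lemmas for bounded VC dimension~\cite{AFN,LS}. We then find a submatrix whose rows have a single type and whose columns have a single type. After scaling, its entries depend almost entirely on the level. A linear dependence among its rows becomes a functional equation for $\phi$, which we solve by the classical method of differencing.

\section{Preliminaries}

We identify $+1$ with ``true,'' and define $F\colon\R^2\to\{-1,+1\}$ by
\[ F(s,t)=+1\iff s>0\text{ and }t>0. \]
The distance between probability distributions is total variation distance. Translating a Gaussian of covariance $W^2I$ by a vector $v$ moves it by at most $\|v\|/W$. The $k$th difference with step $h$ is
\[ \Delta_h^k\phi(z)=\sum_{j=0}^k(-1)^{k-j}\binom kj\phi(z+jh). \]
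Newton's and Lagrange's interpolation formulas, with Cauchy's estimate, give the following.

\begin{fact}\label{fact:interp}
Let $M\ge k\ge1$, and let $P$ be a polynomial of degree less than $k$.
\begin{enumerate}
\item[(i)] Let $\phi$ be defined on $M+1$ consecutive integers, with $|\Delta_1^k\phi|\le\eps$ wherever the difference is defined. If $P$ agrees with $\phi$ at $k$ consecutive points, then $|\phi-P|\le\binom Mk\eps$ throughout.
\item[(ii)] If $|P|\le1$ at $k$ consecutive integers in $[-M,M]$, then $|P|\le(11M/k)^k$ on $[-M,M]$, and the coefficient of $t^m$ in $P$ is at most $(11M/k)^kM^{-m}$ in absolute value.
\end{enumerate}
\end{fact}

\subsection{Analytic tools}

We use two-function hypercontractivity and the entropy form of the geometric Brascamp--Lieb inequality.

\begin{theorem}[{Bonami, Beckner; see~\cite[Ch.~9--10]{OD}}]\label{thm:hyper}
Let $x,x'\in\{-1,+1\}^n$ be uniform and $\rho$-correlated. Then every $f\colon\{-1,+1\}^n\to[0,1]$ satisfies $\E[f(x)f(x')]\le(\E f)^{2/(1+|\rho|)}$.
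\end{theorem}

\begin{theorem}[Barthe~\cite{Bar}, Carlen and Cordero-Erausquin~\cite{CC}; see also~\cite{Leh}]\label{thm:bl}
Let $g$ be a standard Gaussian vector in a Euclidean space. Let $P$ be an independent random orthogonal projection with finitely many values and $\E P=\lambda I$. Let $f\ge0$ be a bounded function of $g$ with mean $m>0$, and put $D=\E[f\mid P,Pg]$. Then
\[ \E[D\ln(D/m)]\le\lambda\E[f\ln(f/m)]. \]
\end{theorem}

\subsection{Combinatorial tools}

\begin{theorem}[Warren~\cite{War}; see~\cite{Alon}]\label{thm:warren}
Any $m$ real polynomials of degree at most $D$ in $l\le m$ variables realize at most $O(Dm/l)^l$ sign patterns in $\{-1,0,+1\}^m$.
\end{theorem}

\begin{theorem}[Pollard; see Haussler~\cite{Hau}]\label{thm:cover}
Let $\mathcal F$ be a family of functions into $[-1,1]$ for which the sets $\{(z,t):f(z)>t\}$ have VC dimension at most $D$. For every probability measure and every $\eps<1/2$, some $(1/\eps)^{O(D)}$ members of $\mathcal F$ form an $\eps$-net of $\mathcal F$ in $L^1$.
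\end{theorem}

\section{Functions with small differences}\label{sec:corner}

In this section, we show that a function with the signs of $F$ and small $k$th differences at $k+2$ consecutive scales must itself be small. Both of our lower bounds end with this fact.

Let $b$ be a sufficiently large absolute integer constant, and let $k\ge2$ be even. For $i=0,1,\dots,k+1$, put
\[ S_i=\{jb^i:j\in\Z,\ |j|\le kb\},\qquad \omega_i=b^{-(i-1)^2/2}. \]
Let $S=\bigcup S_i$ and $\Sigma=S\times S$. Thus $\Sigma$ has $O(k^4)$ points, each of norm $2^{O(k)}$. For $s\in S$, put $\omega(s)=\omega_i$, where $i$ is least with $s\in S_i$. Put $\omega(s,t)=\omega(s)\omega(t)$. A \emph{segment} is a progression $\sigma,\sigma+h,\dots,\sigma+kh$ in $\Sigma$ with $h$ parallel to a coordinate axis.

\begin{theorem}\label{thm:corner}
Let $\phi\colon\Sigma\to\R$ and $\eps\ge0$. Suppose that $F\phi\omega\ge-\eps$ at all points of $\Sigma$ off the axes, and that on every segment
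\begin{equation}\label{eq:diff}
|\Delta_h^k\phi(\sigma)|\le\eps\max_{0\le j\le k}\frac1{\omega(\sigma+jh)}.
\end{equation}
Then $|\phi|\omega\le2^{O(k)}\eps$ throughout $\Sigma$.
\end{theorem}

We first construct two linear relations, one for even polynomials and one for odd polynomials, that are concentrated on complementary scales.

\begin{lemma}\label{lem:g}
For $a\in\{0,1\}$, there are reals $g_{a,0},\dots,g_{a,k+1}$ such that
\begin{align}
&\sum_ig_{a,i}b^{im}=0&&(0\le m<k,\ m\equiv a\bmod2),\label{eq:g1}\\
&g_{a,i}=\omega_i\bigl(\one[i\equiv a\bmod2]+O(b^{-1/2})\bigr),\label{eq:g2}
\end{align}
where the implied constant is independent of $b$ and $k$.
\end{lemma}

\begin{proof}
Let $x_1,\dots,x_k$ be the sequence $1,1,b^{-2},b^{-2},b^{-4},b^{-4},\dots$. Let $g_{a,i}$ be the coefficient of $z^i$ in $G_a$, where
\[ G_0(z)=b^{-1/2}\prod_{l=1}^k(1-x_lz),\qquad G_1(z)=b^{1/2}zG_0(z/b). \]
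Then~\eqref{eq:g1} is clear. Let $e_i$ be the $i$th elementary symmetric function of the $x_l$. Every $i$-element set arises from $\{1,\dots,i\}$ by removing and adding equally many elements. Hence, with $\theta=b^{1-i}$,
\[ 1\le\frac{e_i}{x_1\cdots x_i}\le\prod_{l\le i}\Bigl(1+\frac\theta{x_l}\Bigr)\prod_{l>i}\Bigl(1+\frac{x_l}\theta\Bigr). \]
For even $i$, the right side is $1+O(1/b)$ and $x_1\cdots x_i=b^{1/2}\omega_i$. For odd $i$, the right side is $O(1)$ and $x_1\cdots x_i=\omega_i$. Since also $g_{0,k+1}=0$, this proves~\eqref{eq:g2} for $a=0$. The case $a=1$ follows from $g_{1,0}=0$ and $g_{1,i}/\omega_i=g_{0,i-1}/\omega_{i-1}$.
\end{proof}

The \emph{nodes} are the points $\pm ub^i$ with $u\in\{k+1,\dots,2k\}$ and $0\le i\le k+1$. Such a node lies in $S_i$ and in no earlier set, so its weight is $\omega_i$.

\begin{lemma}\label{lem:1d}
Let $\phi\colon S\to\R$ satisfy~\eqref{eq:diff} on every $(k+1)$-term progression in $S$. Then for all $u\in\{k+1,\dots,2k\}$ and $a\in\{0,1\}$,
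\begin{equation}\label{eq:1d}
\Bigl|\sum_ig_{a,i}\bigl\{\phi(ub^i)+(-1)^a\phi(-ub^i)\bigr\}\Bigr|\le2^{O(k)}\eps.
\end{equation}
Moreover, $\max_S|\phi|\omega\le2^{O(k)}(\eps+\max_{\mathrm{nodes}}|\phi|\omega)$.
\end{lemma}

\begin{proof}
On $S_i$ we have $1/\omega\le\sqrt b/\omega_i$. By Fact~\ref{fact:interp}(i), there is a polynomial $P_i$ of degree less than $k$ with $|\phi-P_i|\le2^{O(k)}\eps/\omega_i$ on $S_i$. The last claim of the lemma follows by applying Fact~\ref{fact:interp}(ii) to $P_i$ and the $k$ nodes $ub^i$.

In~\eqref{eq:1d}, we may replace $\phi(\pm ub^i)$ by $P_i(\pm ub^i)$ at a cost of $2^{O(k)}\eps$. Write $P_j(s)-P_{j-1}(s)=\sum_mc_{jm}s^m$. This polynomial is at most $2^{O(k)}\eps/\omega_j$ in absolute value on $\{lb^j:|l|\le k\}\subseteq S_{j-1}\cap S_j$. By Fact~\ref{fact:interp}(ii),
\begin{equation}\label{eq:coef}
|c_{jm}|\,(2kb^j)^m\le2^{O(k)}\eps/\omega_j.
\end{equation}
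Now substitute $P_i=P_{k+1}-\sum_{j>i}(P_j-P_{j-1})$. By~\eqref{eq:g1}, the term $P_{k+1}$ contributes nothing. What remains is
\[ -2\sum_{j=1}^{k+1}\ \sum_{m\equiv a}c_{jm}u^m\sum_{i<j}g_{a,i}b^{im}. \]
The sequence $\omega_ib^{im}$ is log-concave in $i$, so it is at most $\omega_jb^{jm}$ either for all $i<j$ or for all $i\ge j$. By~\eqref{eq:g1}, the sums of $g_{a,i}b^{im}$ over these two ranges have the same absolute value. The innermost sum is therefore $O(k)\omega_jb^{jm}$, and~\eqref{eq:coef} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:corner}]
Fix $u,v\in\{k+1,\dots,2k\}$. For $x,y\in\{-1,+1\}$, put
\[ \phi_{ij}(x,y)=\omega_i\omega_j\,\phi(xub^i,yvb^j),\qquad Z=\sum_{i,j,x,y}|\phi_{ij}(x,y)|. \]
Fix parities $a,a'$. Let $\Phi(x,y)$ and $\Phi^*(x,y)$ be the sums of $\phi_{ij}(x,y)$ and of $|\phi_{ij}(x,y)|$, respectively, over $i\equiv a$ and $j\equiv a'$. Lemma~\ref{lem:1d} applies to the functions $\omega(t)\phi(\cdot,t)$ and $\omega(s)\phi(s,\cdot)$. Together with~\eqref{eq:g2} and the sign hypothesis, it gives
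\begin{align}
|\Phi(1,y)+(-1)^a\Phi(-1,y)|&\le\gamma,\label{eq:c1}\\
|\Phi(x,1)+(-1)^{a'}\Phi(x,-1)|&\le\gamma,\label{eq:c2}\\
F(x,y)\Phi(x,y)&\ge\Phi^*(x,y)-\gamma,\label{eq:c3}
\end{align}
where $\gamma=O(b^{-1/2})Z+2^{O(k)}\eps$.

Take $y=+1$ if $a=1$, and $y=-1$ if $a=0$. Then $F(-1,y)=(-1)^aF(1,y)$, so~\eqref{eq:c1} and~\eqref{eq:c3} give $\Phi^*(1,y)+\Phi^*(-1,y)\le3\gamma$. By~\eqref{eq:c2} and~\eqref{eq:c3}, the other two values of $\Phi^*$ are at most $5\gamma$. Summing over $a,a'$ gives $Z=O(\gamma)$. For $b$ large enough, this means that $Z\le2^{O(k)}\eps$.

We have proved the theorem at all pairs of nodes. The last claim of Lemma~\ref{lem:1d}, applied in each coordinate in turn, extends it to $\Sigma$.
\end{proof}

\section{Intersections of halfspaces on the hypercube}

We now prove Theorems~\ref{thm:cube} and~\ref{thm:upp}. Let $c_1$ be a large integer, $c_2$ a multiple of $2000$ that is large in terms of $c_1$, and $k$ an even integer that is large in terms of both. Put
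\[ r=2^k,\qquad\eta=2^{-c_1k},\qquad W=\eta^{-3},\qquad n=c_2k, \]
and let $\Sigma,\omega$ be as in Section~\ref{sec:corner}. Until Section~\ref{sec:final}, implied constants do not depend on $c_1$ or $c_2$. We may thus assume that each factor $2^{O(k)}n^{O(1)}$ below is at most $\eta^{-0.001}$.

Let $X=\{x\in\{-1,+1\}^n:\sum x_i=0\}$ and $\mathcal P=X\times\{-W^2,\dots,W^2\}^2$. Let $w=(w_1,w_2)$ be a pair of independent centered Gaussian vectors with covariance $W^2I$ in the hyperplane $\one^\perp\subset\R^n$. It defines an intersection of two halfspaces on $\mathcal P$, namely
\[ F_w(x,y)=F\bigl(\langle w_1,x\rangle-y_1,\ \langle w_2,x\rangle-y_2\bigr). \]
A map $u\colon\mathcal P\to\R^r\setminus\{0\}$ \emph{represents} $F_w$ if $F_w=\sgn\langle u(\cdot),v\rangle$ for some $v\in\R^r$.

\begin{theorem}\label{thm:robust}
Every map $u\colon\mathcal P\to\R^r\setminus\{0\}$ fails to represent $F_w$ with probability greater than $\eta$.
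\end{theorem}

Suppose that $u$ is a counterexample. For each of the finitely many functions $F_w$, choose a vector $v$ that represents it. If there is none, choose any $v$ that is orthogonal to no value of $u$.

A \emph{row} is a pair $p=(x,\theta)\in X\times\R^2$, and a \emph{column} is a pair $w$ as above. Put $K(p,w)=\langle u(x,\lceil\theta\rceil),v\rangle$, where $v$ is the vector chosen for $F_w$. If $\lceil\theta\rceil$ is out of range, use $u(x,0)$ instead. Then $K$ has rank at most $r$ and takes finitely many values, all nonzero.

The \emph{level} of $(p,w)$ is $(\langle w_1,x\rangle,\langle w_2,x\rangle)-\theta$. For $\sigma\in\Sigma$, let $\nu_\sigma$ be the distribution of $(p,w)$ obtained by choosing $x\in X$ uniformly, choosing $w$ independently, and setting $\theta$ so that the level is $\sigma$. Let $\nu$ be the average of the $\nu_\sigma$. Since $\sigma$ is an integer vector, rounding $\theta$ up does not change the value of $F$. Also, $\theta$ is out of range with probability less than $\eta$. Hence
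\begin{equation}\label{eq:sign}
\nu_\sigma\bigl(\sgn K\ne F(\sigma)\bigr)\le2\eta,\qquad\sigma\in\Sigma.
\end{equation}
The $\nu_\sigma$ have the same column marginal. Their row marginals are within $\eta^2$ of each other, since they differ by a small translation of the Gaussian $\theta$.

\subsection{Scaling the rows and columns}

For bounded measurable functions $\alpha(p)$ and $\beta(w)$, put
\[ \tilde K=Ke^{-\alpha-\beta},\qquad G=\ln(|\tilde K|\omega), \]
where $\omega$ is evaluated at the level of the entry. The matrix $\tilde K$ has the same rank and signs as $K$.

\begin{lemma}\label{lem:scale}
There are $\alpha,\beta$ and a function $f(p,w)$ with $0\le f\le\one[G>-1]$ such that
\[ \nu(G>1)\le2\eta,\qquad\E_\nu f\ge\eta/10,\qquad\E_\nu[f\mid p]\le\eta,\qquad\E_\nu[f\mid w]\le\eta. \]
\end{lemma}

\begin{proof}
Consider
\[ J(\alpha,\beta)=\eta\E_\nu[\alpha+\beta]+\E_\nu\max\{G,0\}. \]
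Since $\max\{G,0\}\ge\eta G$, we have $J\ge\eta\E_\nu\ln(|K|\omega)>-\infty$. Fix $\alpha,\beta$ for which $J$ is within $\eta/2$ of its infimum. Replacing $\alpha$ by $\alpha+1$ increases $J$ by at most $\eta-\nu(G>1)$. This proves the first inequality.

Next, let $A$ be a set of rows and $B$ a set of columns. Replace $\alpha$ by $\alpha-1+\one_A$ and $\beta$ by $\beta+\one_B$. Then $G$ rises by $1$ where $p\notin A$ and $w\notin B$, and does not rise elsewhere. Since $J$ cannot fall by more than $\eta/2$,
\begin{equation}\label{eq:nocover}
\eta\,\nu(p\in A)+\eta\,\nu(w\in B)+\nu(G>-1,\ p\notin A,\ w\notin B)\ge\eta/2.
\end{equation}

The functions $f$ with $0\le f\le\one[G>-1]$ and both conditional expectations at most $\eta$ form a weakly compact subset of $L^2(\nu)$. Take one with the largest mean. Let $A$ and $B$ be the rows and columns at which its conditional expectation exceeds $\eta/2$. Each has probability at most $2\E_\nu f/\eta$. Moreover, $f=1$ almost everywhere on the last event in~\eqref{eq:nocover}, since otherwise we could add $\eta(1-f)/2$ to $f$ there. So~\eqref{eq:nocover} gives $5\E_\nu f\ge\eta/2$.
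\end{proof}

\subsection{Large entries are common}

Fix the scaling of Lemma~\ref{lem:scale}. We now use the rank of $K$ to show that entries of moderate size are far more common than entries with $G>1$.

\begin{lemma}\label{lem:mass}
For some $\sigma\in\Sigma$, one has $\nu_\sigma\bigl(|\tilde K|\omega\ge1/(3r)\bigr)\ge\eta^{0.025}$.
\end{lemma}

\begin{proof}
Choose $\sigma$ with $\E_{\nu_\sigma}f\ge\eta/10$. All expectations below refer to $\nu_\sigma$. We have $\E[f\mid w]\le|\Sigma|\eta$. The set of rows with $\E[f\mid p]>2|\Sigma|\eta$ is at most half as likely under $\nu_\sigma$ as under $\nu$, so it has probability at most $\eta^2$. Set $f$ to zero on these rows. Then
\begin{equation}\label{eq:degrees}
\E f\ge\eta/11,\qquad\E[f\mid p]\le\eta^{0.999},\qquad\E[f\mid w]\le\eta^{0.999}.
\end{equation}

\emph{Random rectangles.} Put $T=1000$. Let $\Pi$ be a uniformly random partition of $\{1,\dots,n\}$ into blocks of size $T$. Choose $x$ uniformly among the vectors in $X$ that are constant on each block. Choose $w$ independently, and set $\theta$ so that the level is $\sigma$. Then $(p,w)$ has law $\nu_\sigma$.

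Let $\mathcal B$ consist of $\Pi$ and the sums of $w_1$ and $w_2$ over each block. Since $\theta$ is a function of $x$ and $\mathcal B$, the row and the column are independent given $\mathcal B$. Put
\[ D_1=\E[f\mid p,\mathcal B],\qquad D_2=\E[f\mid w,\mathcal B],\qquad\tau=\eta^{0.99}. \]
We show that little of the mass of $f$ lies where $D_1$ or $D_2$ exceeds $\tau$.

\emph{Row averages.} Condition on $p=(x,\theta)$, and assume that $m=\E[f\mid p]$ is positive. Each $w_i$ is now a fixed vector plus $Wg_i$, where $g_1,g_2$ are independent standard Gaussians in $V=\{\one,x\}^\perp$. They are independent of $\Pi$. Let $P$ be the orthogonal projection of $V$ onto its subspace of vectors constant on each block. Then $\mathcal B$ carries the same information as $(P,Pg_1,Pg_2)$.

The space $V$ is the direct sum of the sum-zero vectors supported on $\{i:x_i=1\}$ and those supported on $\{i:x_i=-1\}$. The projection $P$ preserves each summand. By permutation symmetry, $\E P$ acts on each as a scalar, which equals $(\frac n{2T}-1)/(\frac n2-1)\le1/T$. Theorem~\ref{thm:bl}, applied in $V\oplus V$, gives
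\[ \E[D_1\ln(D_1/m)\mid p]\le\frac mT\ln\frac1m. \]
We always have $D_1\ln(D_1/m)\ge-m$. Also, $\ln(\tau/m)\ge0.009\ln(1/m)$ by~\eqref{eq:degrees}. Therefore
\[ \E\bigl[D_1\one[D_1>\tau]\bigm|p\bigr]\le\frac{m+(m/T)\ln(1/m)}{0.009\ln(1/m)}\le\frac m4. \]
Averaging over $p$ gives $\E[f\one[D_1>\tau]]\le\frac14\E f$.

\emph{Column averages.} Condition on $w$, so that $f$ becomes a function $f_w$ of $x\in X$. Then $\E[D_2^2\mid w]=\E[f_w(x)f_w(x')]$, where $x,x'$ are drawn independently from the same random $\Pi$. Put $\rho=\langle x,x'\rangle/n$. By Hoeffding's inequality for sampling without replacement, $|\rho|>0.001$ has probability $e^{-\Omega(n)}\le\eta^2$.

Given $\rho$, the pair $(x,x')$ is uniform among the pairs in $X^2$ with that inner product. Under the $\rho$-correlated distribution on the cube, these pairs form the most likely of at most $(n+1)^4$ joint types. Extend $f_w$ by zero to the cube. Then Theorem~\ref{thm:hyper} and~\eqref{eq:degrees} give
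\[ \E[D_2^2\mid w]\le(n+1)^4\bigl(\eta^{0.999}\bigr)^{2/1.001}+\eta^2\le\eta^{1.995}. \]
Hence $\E[f\one[D_2>\tau]]\le\E[D_2^2]/\tau\le\eta^{1.005}$.

\emph{The rank bound.} Put $f'=f\one[D_1\le\tau]\one[D_2\le\tau]$. We have shown that $\E f'\ge\eta/20$. Fix $\mathcal B$ with $m_{\mathcal B}=\E[f'\mid\mathcal B]>0$. Draw $r+1$ independent entries $(p^i,w^i)$ with density $f'/m_{\mathcal B}$ relative to the product distribution given by $\mathcal B$.

The matrix $[\omega(\sigma)\tilde K(p^i,w^j)]_{i,j}$ is singular, and its diagonal entries exceed $1/e$ in absolute value. A strictly diagonally dominant matrix is nonsingular, so some entry off the diagonal is at least $1/(3r)$ in absolute value. For $i\ne j$, the pair $(p^i,w^j)$ has density at most $(\tau/m_{\mathcal B})^2$. By the union bound,
\[ \Pr\bigl[|\tilde K|\omega\ge1/(3r)\bigm|\mathcal B\bigr]\ge\frac{m_{\mathcal B}^2}{(r+1)^2\tau^2}. \]
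The mean of the right side over $\mathcal B$ is at least $\eta^{0.02}/(400(r+1)^2)\ge\eta^{0.025}$.
\end{proof}

\subsection{Small differences}

Discard the entries with $G>1$ and average over each level:
\[ K^\circ=\tilde K\one[G\le1],\qquad\phi(\sigma)=\E_{\nu_\sigma}K^\circ. \]
Note that $\nu_\sigma(G>1)\le2|\Sigma|\eta$ for every $\sigma\in\Sigma$.

\begin{lemma}\label{lem:smooth}
The function $\phi$ satisfies~\eqref{eq:diff} on every segment, with $\eps=\eta^{0.09}$.
\end{lemma}

\begin{proof}
Fix a segment $\sigma,\dots,\sigma+kh$, and put $\Lambda=e\max_j1/\omega(\sigma+jh)$. Then $|K^\circ|\le\Lambda$ at these levels. Split the coordinates into $k$ groups of size $c_2$. Draw $w^0$ with the same law as $w$. Given $w^0$, choose a row and a column independently, as follows.
\begin{itemize}
\item The row has $x\in X$ uniform and $\theta=(\langle w_1^0,x\rangle,\langle w_2^0,x\rangle)-\sigma-kh/2$.
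\item For the column, choose a uniform index $i_j$ in the $j$th group and a uniform sign $s_j$, for $j=1,\dots,k$. Let $v$ be the projection of $\sum_js_je_{i_j}$ onto $\one^\perp$, and put $w=(w_1^0+h_1v/2,\ w_2^0+h_2v/2)$.
\end{itemize}
Put $z_j=s_jx_{i_j}$ and $H=\prod_jz_j$. The vector $z$ is uniform and independent of $x$. If exactly $l$ of its coordinates are $+1$, then the level is $\sigma+lh$ and $H=(-1)^{k-l}$. Given $z$, the entry has a law within $\|v\|\,\|h\|/W\le\eta$ of $\nu_{\sigma+lh}$. Hence
\begin{equation}\label{eq:corr}
\bigl|\E[HK^\circ]-2^{-k}\Delta_h^k\phi(\sigma)\bigr|\le2\eta\Lambda,\qquad\Pr[G>1]\le3|\Sigma|\eta.
\end{equation}

Now sample $t=\lceil\eta^{-0.4}\rceil$ rows and $t$ columns independently from the same $w^0$. View $H$ and $K^\circ$ as $t\times t$ matrices. The product of $H$ over the four entries in two distinct rows and two distinct columns has mean
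\[ \E_{x,x'\in X}\prod_{j=1}^k\Bigl(\frac1{c_2}\sum_{i\text{ in group }j}x_ix_i'\Bigr)^2\le(n+1)^2c_2^{-k}\le\eta. \]
Indeed, the mean over the whole cube is $c_2^{-k}$, and $X$ has density at least $1/(n+1)$. Thus the spectral norm satisfies $\E\|H\|^4\le\E\tr\bigl((HH^{\mathsf T})^2\bigr)\le2t^3+\eta t^4\le3t^3$.

Except with probability $3t^2|\Sigma|\eta$, no sampled entry is discarded. In that case the sampled matrix $K^\circ$ has rank at most $r$, and so has trace norm at most $\sqrt r\,t\Lambda$. It follows that
\[ |\E[HK^\circ]|\le\Lambda\bigl(\sqrt r\,(3/t)^{1/4}+3t^2|\Sigma|\eta\bigr)\le2^{O(k)}\eta^{0.1}\Lambda. \]
Together with~\eqref{eq:corr}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:robust}]
By~\eqref{eq:sign}, we have $F\phi\omega\ge-6\eta$ on $\Sigma$. Lemma~\ref{lem:smooth} and Theorem~\ref{thm:corner} therefore give $|\phi|\omega\le2^{O(k)}\eta^{0.09}$ on $\Sigma$. But at the level given by Lemma~\ref{lem:mass},
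\[ F\phi\omega\ge\frac{\eta^{0.025}-2|\Sigma|\eta-2\eta}{3r}-6\eta\ge\eta^{0.03}, \]
a contradiction.
\end{proof}

\subsection{Lower bounds on the sign-rank}\label{sec:final}

From here on, $c_1$ and $c_2$ are fixed and are absorbed in the asymptotic notation.

\begin{proof}[Proof of Theorem~\ref{thm:cube}]
Write $y_1+W^2$ and $y_2+W^2$ in binary. This identifies $\mathcal P$ with a subset of a hypercube of dimension $O(k)$, on which $x$ and $y$ are affine functions of the bits. Each $F_w$ is then the restriction of an intersection of two halfspaces on that hypercube. By Theorem~\ref{thm:robust}, these functions form a class of sign-rank greater than $2^k$. The theorem follows because $\rk(\mathcal C_n)$ is nondecreasing in $n$.
\end{proof}

It remains to reduce the number of halfspaces to $2^{O(k)}$. We do so by counting sign patterns, following Alon, Frankl, and R\"odl~\cite{AFR}.

\begin{proof}[Proof of Theorem~\ref{thm:upp}]
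View $u$ as a $|\mathcal P|\times r$ matrix. The signs of its minors determine its oriented matroid, and hence the set of functions that it represents. There are $2^{O(kr)}$ minors, each of degree at most $r$ in $|\mathcal P|r$ variables. By Theorem~\ref{thm:warren}, at most $\exp(2^{O(k)})$ such sets occur.

By Theorem~\ref{thm:robust}, any one of these sets contains $m$ independently drawn functions $F_w$ with probability at most $e^{-\eta m}$. So there is a list of $m=2^{O(k)}$ functions $F_w$ that forms a class of sign-rank greater than $2^k$.

Let $A$ have rows $\mathcal P$ and one column for each of the $2m$ halfspaces in this list. Then $\rk(A)=O(k)$, and $A$ has $2^{O(k)}$ rows and columns. The matrix of the list is a submatrix of $A\wedge A$, so $\rk(A\wedge A)>2^k$. To obtain a prescribed input length, take $k$ to be a small constant multiple of that length and repeat rows and columns.
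\end{proof}

\section{Intersections of halfspaces in fixed dimension}

In this section we prove Theorem~\ref{thm:fixed}. For the lower bound it suffices to take $d=14$. Let $r$ be a large even integer, and let $K_0$ be a matrix of rank at most $r$ with the signs of $\HS_{N,14}\wedge\HS_{N,14}$. We will show that $N\le2^{O(r^3)}$. The notation of the previous section is no longer in force.

Let $S$ be the set from Section~\ref{sec:corner} with $k=r$, and put
\[ D=\operatorname{lcm}(1,\dots,r)^2,\qquad L=16r^5D\max S,\qquad\Gamma=\{-L,\dots,L\}^2. \]
Let $\mathcal Q$ be the set of maps $Q(i)=Q_0+Q_1i+Q_2i^2$ with $Q_j\in\Z^2$ and $\|Q_j\|_\infty\le4r^2L$. The quantities $D$, $L$, and $|\mathcal Q|$ are all $2^{O(r)}$. The main step is to extract from $K_0$ a matrix that depends almost entirely on $Q(i)$.

\begin{theorem}\label{thm:ramsey}
For every constant $C\ge1$ there is a constant $C'$ with the following property. Put $\delta=2^{-Cr^2}$ and suppose that $N\ge2^{C'r^3}$. Then there are a matrix $M$ of rank at most $r$, indexed by $\{0,\dots,r\}\times\mathcal Q$, and a function $\phi\colon\Gamma\to\R$ such that:
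\begin{enumerate}
\item[(i)] $|M(i,Q)-\phi(Q(i))|\le\delta$ whenever $Q(i)\in\Gamma$;
\item[(ii)] $\sgn\phi=F$ off the axes;
\item[(iii)] $\max|\phi|\ge1/r$.
\end{enumerate}
\end{theorem}

\subsection{Preparatory work}

We use three parameters: an accuracy $\eps=2^{-\Theta(r^2)}$, sufficiently small in terms of $C$; a number of types $n=(1/\eps)^{O(r)}$; and a scale $W=\lceil(n/\eps)^6\rceil=2^{O(r^3)}$. We choose $C'$ so that $N\ge W^5$.

A \emph{row} $p=(p_1,p_2)$ or a \emph{column} $\ell=(\ell_1,\ell_2)$ is now a pair of vectors in $\R^{14}$. The \emph{level} of $(p,\ell)$ is $(\langle p_1,\ell_1\rangle,\langle p_2,\ell_2\rangle)$. Let $K(p,\ell)$ be the entry of $K_0$ at the grid points nearest to $W^3p$ and $W^3\ell$. Then $K$ has rank at most $r$ and no zero entries. If all four vectors have norm at most $W^2$, the rounded vectors have level equal to $W^6$ times the original level, up to $O(W^5)$. For such vectors, $K$ has sign $F(\sigma)$ at every integer level $\sigma$ off the axes.

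Write $\R^{14}=\R^3\oplus\R^3\oplus\R^4\oplus\R^4$. Let $g=(g_1,g_2)$ be two independent Haar-distributed orthogonal matrices. A \emph{position} is a pair $\xi=(\xi_1,\xi_2)$ of vectors in $\Z^6$ of norm at most $\sqrt W$. A \emph{random row} and a \emph{random column} at position $\xi$ are given by
\[ p_j=g_j(\xi_j,Wz_j,0),\qquad\ell_j=g_j(\xi_j,0,Wz_j)\qquad(j=1,2), \]
where the $z_j$ are fresh standard Gaussians in $\R^4$. All random rows and columns share the same $g$ and are independent given $g$.

We write a position as a $6$-tuple over the ring $\Z\times\Z$, identifying an integer $i$ with $(i,i)$. The level of a random row and a random column is then the inner product of their positions. The next lemma says that small averages do not otherwise depend on the positions.

\begin{lemma}\label{lem:move}
Let $\Psi$ be a fixed $[0,1]$-valued function of at most three random rows and two random columns. Let $\zeta,\zeta'$ be two positions for the last column that give the same level with each row. Let $\Psi_\zeta$ be the average of $\Psi$ over the last column at position $\zeta$, with $g$ and the other arguments held fixed. Then
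\[ \E(\Psi_\zeta-\Psi_{\zeta'})^2=O(1/W). \]
The same holds with rows and columns interchanged.
\end{lemma}

\begin{proof}
Expanding the square gives an alternating sum of four expectations of one bounded function of at most three rows and three columns. It suffices to show that the four distributions are within $O(1/W)$ of each other.

By orthogonal invariance, we need only compare the laws of the Gram matrices, separately for $j=1,2$. The row--column block is the same constant in all four cases. The row--row block has the same law in all four cases and is independent of the column--column block. The latter, divided by $W^2$, is the Gram matrix of three standard Gaussians in $\R^4$, translated by a constant matrix of norm $O(1/W)$. This Wishart matrix has density proportional to $e^{-\tr(Y)/2}$ on the cone of positive definite $Y$. That density is unimodal along every line and decays exponentially. Hence a translation of norm $O(1/W)$ moves it by $O(1/W)$.
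\end{proof}

Our scalings will be defined by a row $q$ and a column $m$, which we call \emph{anchors}. Put
\[ \chi(p,\ell;q,m)=\frac{K(p,\ell)\,|K(q,m)|}{|K(p,m)|\,|K(q,\ell)|}. \]
For fixed anchors, this matrix has the same rank and signs as $K$. We say that $(q,m)$ \emph{fits} $(p,\ell)$ if $1/r\le|\chi(p,\ell;q,m)|\le r$.

\begin{lemma}\label{lem:anchor}
Let $(p,\ell)$ and $(q,m)$ be independent samples from any product distribution on rows and columns, and let $0<\eta<1$. For all but a $2\eta$ fraction of $(p,\ell)$, the pair $(q,m)$ fits with probability at least $\eta^{r+3}/(2(r+1)^4)$.
\end{lemma}

\begin{proof}
Put $\gamma_0=\eta^{r+2}/(2(r+1)^2)$ and $\gamma_1=\eta/(r+1)^2$. Call $\ell$ and $m$ \emph{linked at $p$} if $(q,m)$ fits $(p,\ell)$ with probability at least $\gamma_0$ over $q$.

Any $r+1$ columns satisfy a nontrivial relation $\sum_jc_jK(\cdot,\ell^j)=0$. At each row, the ratio of the largest term to the second largest, in absolute value, lies in $[1,r]$. Classify the rows by the indices $(j,j')$ of these two terms. If $p$ and $q$ are both in class $(j,j')$, then $(q,\ell^{j'})$ fits $(p,\ell^j)$. So two of the columns are linked at $p$ unless the class of $p$ has measure less than $\gamma_0$. That exception has probability at most $(r+1)^2\gamma_0$.

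Call $p$ \emph{bad} if at least an $\eta$ fraction of the columns are each linked at $p$ to less than a $\gamma_1$ fraction of the columns. For a bad $p$, all of $r+1$ random columns are of this kind with probability at least $\eta^{r+1}$. Given that event, no two are linked with probability at least $1-\binom{r+1}2\gamma_1/\eta\ge1/2$. Hence $p$ is bad with probability at most $2(r+1)^2\gamma_0/\eta^{r+1}=\eta$.

For all but a $2\eta$ fraction of $(p,\ell)$, the column $\ell$ is therefore linked at $p$ to at least a $\gamma_1$ fraction of the columns. For such a pair, the anchors fit with probability at least $\gamma_0\gamma_1$.
\end{proof}

\subsection{A homogeneous submatrix}

We use the following positions, where $0\le i\le r$, $Q\in\mathcal Q$, and $\sigma,\kappa\in\Gamma$.
\[
\begin{array}{l|ll}
&\text{row}&\text{column}\\\hline
\text{main}&(1,0,0,\,1,i,i^2)&(0,1,0,\,Q_0,Q_1,Q_2)\\
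\sigma\text{-probe}&(1,\sigma,0,\,0,0,0)&(\sigma,1,0,\,0,0,0)\\
\kappa\text{-anchor}&(0,\kappa,1,\,0,0,0)&(\kappa,0,\kappa,\,0,0,0)
\end{array}
\]
Main row $i$ and main column $Q$ have level $Q(i)$. A $\sigma$-probe has level $\sigma$ with every main position on the other side. A $\kappa$-anchor has level $\kappa$ with every main position, every probe, and the $\kappa$-anchor on the other side.

Let $\bar\chi$ be $\chi/(5r)$ truncated to $[-1,1]$. We first classify the rows by their behavior on the probes.

\begin{lemma}\label{lem:types}
There is a partition of the rows into $n$ types, with a representative for each type, all depending on $g$, such that the following hold for each main position $i$.
\begin{enumerate}
\item[(i)] Let $\mu_i$ be the law, given $g$, of the type of a random row at that position. Then the expected distance between $\mu_i$ and $\mu_0$ is $O(\eps)$.
\item[(ii)] Let $p$ be such a row and $p^*$ the representative of its type. Let $\ell$ be a random $\sigma$-probe and $q,m$ random $\kappa$-anchors, for any $\sigma,\kappa\in\Gamma$. Then
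\[ \E|\bar\chi(p,\ell;q,m)-\bar\chi(p^*,\ell;q,m)|=O(|\Gamma|^2\eps^{1/3}). \]
\end{enumerate}
The same holds for columns, with $Q=0$ in place of $i=0$.
\end{lemma}

\begin{proof}
Let $H\cong\R^7$ be the sum of the two middle summands of $\R^{14}$. Condition on the restrictions of $g_1,g_2$ to $H^\perp$. Probe columns and anchor columns depend on $g$ only through these restrictions. On $H$, each $g_j$ is a uniformly random isometry onto the known subspace $g_jH$.

Define a reference distribution on $(\ell,q,m)$ as follows. Choose $\sigma,\kappa\in\Gamma$ uniformly, and draw a $\sigma$-probe $\ell$ and $\kappa$-anchors $q,m$. Then replace the component of each $q_j$ in $g_jH$ by $W$ times a fresh standard Gaussian in that subspace.

Write $K(p,\ell)=\langle u(p),v(\ell)\rangle$ with vectors in $\R^r$. For fixed $(\ell,q,m,t)$, the event $\bar\chi(p,\ell;q,m)>t$ is determined by the signs of three linear forms in $u(p)$. By Theorem~\ref{thm:warren}, the VC dimension in Theorem~\ref{thm:cover} is $O(r)$ for the finite family of functions $\bar\chi(p,\cdot\,;\cdot,\cdot)$. So there are $n=(1/\eps)^{O(r)}$ representatives such that every row is within $\eps$ of one of them under the reference distribution. This defines the types, which do not depend on the action of $g$ on $H$.

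Given the conditioning, the joint law of two random rows whose first three position coordinates are fixed is determined by the law of the Gram matrices of their components in $g_1H$ and $g_2H$. As in Lemma~\ref{lem:move}, changing their last three position coordinates moves this law by $O(1/W)$. Now $\E\|\mu_i-\mu_0\|_2^2$ is an alternating sum of four probabilities that two rows have the same type. It is therefore $O(1/W)$, and Cauchy--Schwarz gives (i).

For (ii), the same observation lets us assume, at a cost of $O(1/W)$, that $p$ has position $(1,0,0,0,0,0)$. Condition also on $p$. Let $Wy_j$ be the component of the true anchor $q_j$ in $g_jH$. Let $y_j'$ be the part of $y_j$ orthogonal to the component of $p_j$ in that subspace.

The parallel part of $y_j$ is a standard Gaussian. Independently, $y_j'$ has a uniformly random direction in six dimensions and the length of a standard Gaussian in $\R^3$. So $y_j$ has density $O(\|y_j'\|^{-3})$ relative to its reference law, and $\Pr[\|y_j'\|<\rho]=O(\rho^3)$. For uniformly random $\sigma,\kappa$, the expectation in (ii) is therefore $O(\rho^{-6}\eps+\rho^3)$. Take $\rho=\eps^{1/9}$. Fixing $\sigma$ and $\kappa$ costs a factor of $|\Gamma|^2$.

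The proof for columns is the same, with the two copies of $\R^4$ interchanged.
\end{proof}

We now sample the submatrix. Given $g$, draw a type from $\mu_0$. Draw independent rows $p^0,\dots,p^r$ at the main positions, each conditioned on having that type. If the type has probability zero at some position, omit the conditioning there. Independently, draw columns $\ell^Q$, for $Q\in\mathcal Q$, in the same way. By Lemma~\ref{lem:types}(i), the conditioning changes the law of any single row or column, given $g$, by $O(\eps)$ on average.

An \emph{edge} is a pair $e=(i,Q)$ whose level $Q(i)$ lies in $\Gamma$. Write $\bar\chi(e)=\bar\chi(p^i,\ell^Q;q,m)$.

\begin{lemma}\label{lem:equal}
Let $q,m$ be random $\kappa$-anchors. Any two edges $e,e'$ of the same level satisfy
\[ \E|\bar\chi(e)-\bar\chi(e')|=O(|\Gamma|^2\eps^{1/3}). \]
\end{lemma}

\begin{proof}
Let the level be $\sigma$, and write $\sigma$ also for the constant map in $\mathcal Q$. Edges $(i,Q)$ and $(i',Q')$ of level $\sigma$ are joined through $(i,\sigma)$ and $(i',\sigma)$. We may thus assume that $e$ and $e'$ share a row or a column. By symmetry, let $e=(i,Q)$ and $e'=(i',Q)$ with $i\ne i'$. Put
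\[ \Psi=\tfrac12|\bar\chi(p^i,\ell;q,m)-\bar\chi(p^{i'},\ell;q,m)|. \]

At a cost of $O(\eps)$, replace $\ell^Q$ by an unconditioned column $\ell$ at the same position. By Lemma~\ref{lem:types}(i), except with probability $O(\eps)$, the chosen row type has mass at least $\eps/n$ under both $\mu_i$ and $\mu_{i'}$. On this event, the pair $(p^i,p^{i'})$ has density at most $(n/\eps)^2$ relative to two unconditioned rows. By Lemma~\ref{lem:move}, moving $\ell$ to the $\sigma$-probe position therefore changes $\E\Psi$ by
\[ O\bigl(\eps+(n/\eps)^2W^{-1/2}\bigr)=O(\eps). \]
On the same event, the two rows have the same representative. The triangle inequality and Lemma~\ref{lem:types}(ii), applied to each row separately, complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ramsey}]
We first find a suitable scaling for each level, and then show that one of these scalings serves all levels.

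Put $\eta=1/(10|\Gamma|)$ and $c=\eta^{r+3}/(2(r+1)^4)=2^{-O(r^2)}$. Fix $\kappa\in\Gamma$, and let $p,\ell$ be an unconditioned row and column at the positions of the edge $(0,\kappa)$. Consider the probability, given $g,p,\ell$, that random $\kappa$-anchors fit $(p,\ell)$. Move $m$ to the position of $\ell$, and then move $q$ to the position of $p$. All levels remain equal to $\kappa$. By Lemma~\ref{lem:move}, the probability changes by $O(W^{-1/2})$ on average. After the moves, Lemma~\ref{lem:anchor} applies for each $g$.

Hence random $\kappa$-anchors fit $(p^0,\ell^\kappa)$ with conditional probability at least $c/2$, except on an event of probability $2\eta+O(\eps+W^{-1/2}/c)$. By a union bound, Lemma~\ref{lem:equal}, and Markov's inequality, we can fix $g$ and the submatrix so that the following hold, provided $\eps$ is small enough.
\begin{itemize}
\item All vectors in the chosen rows and columns have norm at most $W^2$.
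\item For every $\kappa$, random $\kappa$-anchors fit $(p^0,\ell^\kappa)$ with probability at least $c/2$.
\item For every $\kappa$, the sum of $|\bar\chi(e)-\bar\chi(e')|$ over all pairs of edges of equal level has mean less than $c\delta/(10r)$ over the $\kappa$-anchors.
\end{itemize}
For each $\kappa$, we can then fix anchors that fit and make this sum at most $\delta/(5r)$. Let $M_\kappa(i,Q)=\chi(p^i,\ell^Q;q,m)$ be the resulting matrix. It has rank at most $r$, and
\begin{equation}\label{eq:tight}
1/r\le|M_\kappa(0,\kappa)|\le r.
\end{equation}

Let $B_\kappa\subseteq\Gamma$ be the set of levels at which some entry of $M_\kappa$ is at most $4r$ in absolute value. At each level in $B_\kappa$ the truncation in $\bar\chi$ is inactive, so the entries of $M_\kappa$ at that level are within $\delta$ of each other. By~\eqref{eq:tight}, we have $\kappa\in B_\kappa$. Choose $\kappa$ with $|B_\kappa|$ as large as possible. We claim that $B_\kappa=\Gamma$.

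Suppose that $\sigma\in\Gamma\setminus B_\kappa$, and take any $\lambda\in B_\kappa$. Rows $0,1$ and two suitable affine maps in $\mathcal Q$ form a $2\times2$ submatrix with levels
\[ \begin{pmatrix}\lambda&\sigma\\\sigma&\lambda\end{pmatrix}. \]
Consider the product of its diagonal entries divided by the product of the other two. This ratio is unchanged by scaling rows and columns. In $M_\kappa$, its absolute value is at most $(4r+\delta)^2/(4r)^2\le2$. In $M_\sigma$, the entries at level $\sigma$ are at most $2r$ in absolute value. So one of the two entries of $M_\sigma$ at level $\lambda$ is at most $4r$ in absolute value, that is, $\lambda\in B_\sigma$. Thus $B_\sigma\supseteq B_\kappa\cup\{\sigma\}$, contrary to the choice of $\kappa$.

The theorem now holds with $M=M_\kappa$ and $\phi(\sigma)=M_\kappa(0,\sigma)$.
\end{proof}

\subsection{Bounds on the sign-rank}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
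For the lower bound, we show that the conclusion of Theorem~\ref{thm:ramsey} is impossible when $C$ is a large constant. This gives $N<2^{C'r^3}$, as required.

The $r+1$ rows of $M$ satisfy a relation $\sum_ic_iM(i,\cdot)=0$ with all $|c_i|\le1$ and $c_{i_0}=1$ for some $i_0$. Put $d_i=(i-i_0)^2$. Using the column $Q(i)=z+d_it$, where $z,t\in\Z^2$, we obtain
\begin{equation}\label{eq:fe}
\Bigl|\phi(z)+\sum_{i\ne i_0}c_i\phi(z+d_it)\Bigr|\le(r+1)\delta
\end{equation}
whenever all the arguments lie in $\Gamma$.

Let $h\in\Z^2$. For each set $I\subseteq\{0,\dots,r\}\setminus\{i_0\}$, apply~\eqref{eq:fe} at the integer vectors
\[ z_I=z+|I|Dh,\qquad t_I=-\sum_{i\in I}\frac D{d_i}h. \]
For $i\ne i_0$, the point $z_I+d_it_I$ does not depend on whether $i\in I$. The $i$th term thus cancels in the alternating sum over $I$, leaving
\begin{equation}\label{eq:fd}
|\Delta_{Dh}^r\phi(z)|\le2^r(r+1)\delta\qquad\text{if }\|z\|_\infty+2r^3D\|h\|_\infty\le L.
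\end{equation}

For each $z_0\in\{0,\dots,D-1\}^2$, the function $\sigma\mapsto\phi(z_0+D\sigma)$ on $S\times S$ has the signs of $F$ off the axes. Since $\omega\le1$, it satisfies~\eqref{eq:diff} with $2^r(r+1)\delta$ in place of $\eps$. Theorem~\ref{thm:corner} shows that $|\phi|\le2^{O(r)}\delta$ on $\{0,\dots,rD-1\}^2$.

Next use~\eqref{eq:fd} with unit vectors $h$, and apply Fact~\ref{fact:interp} in each coordinate in turn. This gives $|\phi(z)|\le L^{O(r)}\delta$ whenever $\|z\|_\infty\le L-4r^3D$. Finally, take any $z\in\Gamma$. Let $t$ have coordinates $\pm4r^3D$, with signs opposite to those of $z$. All points $z+d_it$ with $i\ne i_0$ lie in the smaller square, so~\eqref{eq:fe} extends the bound to $z$. In all, $\max|\phi|\le2^{O(r^2)}\delta$, with an implied constant independent of $C$. For large $C$, this contradicts Theorem~\ref{thm:ramsey}(iii).

For the upper bound, Newman~\cite{New} gives a rational function $P/R$ of degree $O(\log N)$, with $R>0$, that is within $1/3$ of $\sgn t$ for $1/2\le|t|\le dN^2+1$. As in~\cite{BRS}, the polynomial
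\[ P(s)R(t)+P(t)R(s)-R(s)R(t) \]
has sign $F(s,t)$ on that range. Substitute $s=\langle x,y\rangle-\frac12$ and $t=\langle x',y'\rangle-\frac12$. Each column of the resulting matrix is a polynomial of degree $O(\log N)$ in the $2d$ variables $x,x'$, so its rank is $O(\log N)^{2d}$.
\end{proof}

{\small
\begin{thebibliography}{99}

\bibitem{APS} J.~Alman, S.~Patel, and R.~A. Servedio. Learning functions of halfspaces. arXiv:2603.08700, 2026.

\bibitem{Alon} N.~Alon. Tools from higher algebra. In \emph{Handbook of Combinatorics}, Elsevier, 1995.

\bibitem{AFN} N.~Alon, E.~Fischer, and I.~Newman. Efficient testing of bipartite graphs for forbidden induced subgraphs. \emph{SIAM J. Comput.}, 37(3), 2007.

\bibitem{AFR} N.~Alon, P.~Frankl, and V.~R\"odl. Geometrical realization of set systems and probabilistic communication complexity. In \emph{Proc.\ 26th FOCS}, 1985.

\bibitem{Bar} F.~Barthe. On a reverse form of the Brascamp--Lieb inequality. \emph{Invent. Math.}, 134, 1998.

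\bibitem{BRS} R.~Beigel, N.~Reingold, and D.~A. Spielman. PP is closed under intersection. \emph{J. Comput. Syst. Sci.}, 50(2), 1995.

\bibitem{BJ} M.~Bun and M.~Juvekar. UPP$^{\mathrm{cc}}$ is not closed under intersection. arXiv:2610.37634, 2026.

\bibitem{BMT} M.~Bun, N.~S. Mande, and J.~Thaler. Sign-rank can increase under intersection. \emph{ACM Trans. Comput. Theory}, 13(4), 2021.

\bibitem{CC} E.~A. Carlen and D.~Cordero-Erausquin. Subadditivity of the entropy and its relation to Brascamp--Lieb type inequalities. \emph{Geom. Funct. Anal.}, 19, 2009.

\bibitem{For} J.~Forster. A linear lower bound on the unbounded error probabilistic communication complexity. \emph{J. Comput. Syst. Sci.}, 65(4), 2002.

\bibitem{HHPTZ} H.~Hatami, P.~Hatami, W.~Pires, R.~Tao, and R.~Zhao. Lower bound methods for sign-rank and their limitations. In \emph{Proc.\ APPROX/RANDOM}, 2022.

\bibitem{Hau} D.~Haussler. Decision theoretic generalizations of the PAC model for neural net and other learning applications. \emph{Inf. Comput.}, 100(1), 1992.

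\bibitem{KR} B.~Klartag and O.~Regev. Quantum one-way communication can be exponentially stronger than classical communication. In \emph{Proc.\ 43rd STOC}, 2011.

\bibitem{KM} J.~Korman and R.~J. McCann. Optimal transportation with capacity constraints. \emph{Trans. Amer. Math. Soc.}, 367, 2015.

\bibitem{Leh} J.~Lehec. Representation formula for the entropy and functional inequalities. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, 49(3), 2013.

\bibitem{LS} L.~Lov\'asz and B.~Szegedy. Regularity partitions and the topology of graphons. In \emph{An Irregular Mind}, Springer, 2010.

\bibitem{MP} M.~L. Minsky and S.~A. Papert. \emph{Perceptrons}. MIT Press, 1969.

\bibitem{New} D.~J. Newman. Rational approximation to $|x|$. \emph{Michigan Math. J.}, 11(1), 1964.

\bibitem{OD} R.~O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem{OS} R.~O'Donnell and R.~A. Servedio. New degree bounds for polynomial threshold functions. In \emph{Proc.\ 35th STOC}, 2003.

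\bibitem{PS} R.~Paturi and J.~Simon. Probabilistic communication complexity. \emph{J. Comput. Syst. Sci.}, 33(1), 1986.

\bibitem{RS} A.~A. Razborov and A.~A. Sherstov. The sign-rank of AC$^0$. \emph{SIAM J. Comput.}, 39(5), 2010.

\bibitem{She1} A.~A. Sherstov. The intersection of two halfspaces has high threshold degree. arXiv:0910.1862, 2009.

\bibitem{She2} A.~A. Sherstov. Optimal bounds for sign-representing the intersection of two halfspaces by polynomials. arXiv:0910.4224, 2009.

\bibitem{She4} A.~A. Sherstov. The pattern matrix method. \emph{SIAM J. Comput.}, 40(6), 2011.

\bibitem{She3} A.~A. Sherstov. The hardest halfspace. arXiv:1902.01765, 2019.

\bibitem{War} H.~E. Warren. Lower bounds for approximation by nonlinear manifolds. \emph{Trans. Amer. Math. Soc.}, 133, 1968.

\end{thebibliography}
}
\end{document}
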